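\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\RW}{\mathrm{RW}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\tp}{\widetilde p}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title[Modified log-Sobolev inequalities for the interchange process]{Modified log-Sobolev inequalities for the interchange process and for a single particle}
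\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every finite connected regular graph the modified log-Sobolev constant of the interchange process is comparable, up to a universal factor, with that of a single random walk. This is an entropic counterpart of Aldous' spectral gap identity. On irregular graphs the loss is at most the ratio of the logarithms of the largest and the smallest degree.

As a consequence we answer a question of Salez on coloured exclusion processes: the choice of colours may speed up the decay of entropy by an unbounded factor, but a single particle is always the slowest case, up to a constant. We also obtain Beckner inequalities and moment estimates for random permutations, with gradients taken along the edges of a graph.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and informal presentation}

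For a reversible Markov chain the Poincar\'e inequality describes the decay of variance, and the modified log-Sobolev inequality describes the decay of relative entropy. The latter is also a source of concentration estimates. Adamczak, Polaczyk, and Strzelecki \cite{APS} showed that it is equivalent to a family of Beckner inequalities and that it implies moment bounds with subgaussian growth of constants. Both inequalities tensorize, so a system of independent particles has the same constants as one particle. It is natural to ask what remains of this principle when the particles exclude each other.

The basic model is the \emph{interchange process}. Each vertex of a finite connected graph carries one labelled particle, and the particles at the ends of each edge are swapped at rate one. Each particle then performs a random walk. Aldous conjectured, and Caputo, Liggett, and Richthammer \cite{CLR} proved, that the interchange process and the random walk have the same spectral gap.

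Much less is known about the optimal constants $\rho_0^{\IP}$ and $\rho_0^{\RW}$ with which the two processes satisfy the modified log-Sobolev inequality
\begin{equation}\label{eq:mLSI}
 \rho_0\Ent(f)\le \calE(f,\log f).
\end{equation}
The order of $\rho_0^{\IP}$ was found for the complete graph by Gao--Quastel \cite{GQ}, Goel \cite{Goel}, and Bobkov--Tetali \cite{BT}, and for the star in \cite{Goel}. These proofs use inductions that depend on the symmetry of the graph. Salez \cite[Question~2]{Salez} considered the coloured exclusion processes on a regular graph, a family which contains both the random walk and the interchange process. He asked whether the choice of colours can change $\rho_0$ by more than a universal factor. He also pointed out the main obstacle: \eqref{eq:mLSI} cannot be transferred between chains by comparing their Dirichlet forms.

In the regular case our main result reads as follows.

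\begin{theorem}\label{thm:intro}
There is a universal constant $c>0$ such that on every finite connected regular graph
\[
 c\,\rho_0^{\RW}\le \rho_0^{\IP}\le \rho_0^{\RW}.
\]
\end{theorem}

Thus the rate of entropy decay of a chain with $n!$ states is determined, up to a constant, by a chain with $n$ states. The point is that $c$ does not depend on the degree $d$. An argument passing through the usual log-Sobolev inequality loses a factor $\log d$, already on the complete graph.

A version for all weighted graphs is stated in Section~\ref{sec:main}. There it is reduced to one estimate, which we prove in Section~\ref{sec:energy}. Applications are presented in Section~\ref{sec:applications}.

\subsection{General setting}

Let $V$ be a set with $n\ge2$ elements. Let $c_{xy}=c_{yx}\ge0$, with $c_{xx}=0$, be conductances which make $V$ a connected graph. Put $c_x=\sum_y c_{xy}$, $P(x,y)=c_{xy}/c_x$, and
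\[
 d=\min_{c_{xy}>0}\frac1{P(x,y)},\qquad d_+=\max_{c_{xy}>0}\frac1{P(x,y)} .
\]
For unit conductances $d$ and $d_+$ are the smallest and the largest degree. Sums over $x,y$ run over ordered pairs. The random walk is reversible with respect to the uniform measure on $V$, with Dirichlet form
\[
 \calE^{\RW}(f,g)=\frac1{2n}\sum_{x,y}c_{xy}(f(x)-f(y))(g(x)-g(y)).
\]
Let $\mathfrak S$ be the set of bijections $\sigma\colon V\to[n]=\{1,\dots,n\}$, and let $\pi$ be the uniform measure on it. We call $\sigma_x$ the label at $x$. The configuration $\sigma^{xy}$ is obtained from $\sigma$ by swapping the labels at $x$ and $y$. The interchange process has the Dirichlet form
\[
 \calE^{\IP}(f,g)=\frac14\sum_{x,y}c_{xy}\sum_{\sigma}\pi(\sigma)(f(\sigma^{xy})-f(\sigma))(g(\sigma^{xy})-g(\sigma)).
\]
The letters $C,c$ without indices denote positive universal constants, which may change from line to line.

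\subsection{Functional inequalities}

Besides $\rho_0$, consider the optimal constants in the Poincar\'e inequality $\lambda\Var(f)\le\calE(f,f)$ and in the log-Sobolev inequality $\rho_1\Ent(f^2)\le\calE(f,f)$. One always has $4\rho_1\le\rho_0\le2\lambda$ (see \cite{BT}). For the random walk, Salez, Tikhomirov, and Youssef \cite{STY} showed that $\rho_0\le C\rho_1\log(2d_+)$.

General estimates for the interchange process have mostly been obtained by comparing quadratic forms; see Alon--Kozma \cite{AK}, Hermon--Salez \cite{HS}, and the recent work of Alon \cite{Alon}. Bristiel and Caputo \cite{BC} compare one particle with many for an entropy constant which, on graphs, is equivalent to $\rho_1$. The next example shows that quadratic forms known up to constants do not determine the order of $\rho_0$.

\begin{example}\label{ex:layers}
Let $V=[m]\times[m]\times\{0,1\}$ with $m$ large. Join distinct vertices $(a,b,\varepsilon)$ and $(a',b',\varepsilon')$ if $a=a'$ and $\varepsilon\varepsilon'=0$, or if $b=b'$ and $\varepsilon\varepsilon'=1$. This graph is $(2m-1)$-regular. Give every edge conductance $1/m$. Let $f$ equal $1$ at the points $(1,b,0)$, $1/\log m$ at the points $(1,b,1)$, and $1/m$ elsewhere. Then $n\Ent(f)\ge cm\log m$ and $n\calE^{\RW}(f,\log f)\le Cm\log\log m$, so
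\[
 \rho_0^{\IP}\le\rho_0^{\RW}\le C\frac{\log\log m}{\log m}.
\]
Now connect $(a,b,\varepsilon)$ to $(a',b',\varepsilon')$ through $(a,b_1,0)$, $(a,b_2,1)$, $(a',b_2,1)$, $(a',b_3,0)$, where $b_1,b_2,b_3$ are independent and uniform. For a uniform pair of endpoints, each edge is used with probability at most $C/m^3$. The method of canonical paths (see \cite[Section~3.2]{HS}) therefore shows that $C\calE^{\IP}(f,f)$ dominates the form of the complete graph with conductances $1/n$. For that graph $\rho_0^{\IP}$ is of order one.
\end{example}

\section{From one particle to the interchange process}\label{sec:main}

\subsection{Main result}

From now on we write
\[
 \rho=\rho_0^{\RW},\qquad R=\log\bigl(2\min(d_+,n)\bigr).
\]
Note that $R\ge\log(2d)$, with equality on regular graphs. The next theorem therefore contains Theorem~\ref{thm:intro}.

\begin{theorem}\label{thm:main}
For every connected weighted graph,
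\[
 c\,\frac{\log(2d)}{R}\,\rho_0^{\RW}\le\rho_0^{\IP}\le\rho_0^{\RW}.
\]
\end{theorem}

The upper bound follows by testing \eqref{eq:mLSI} on functions of the position of one particle.

For the lower bound we reveal the labels in random order, as in the martingale method of \cite{LY,GQ,Goel}. This expresses the entropy through functions of one particle which are defined only on the set $U$ of unrevealed vertices. To apply the inequality for the random walk we have to extend them to $V$. A Lipschitz extension loses the factor $R$, which we can afford when $U$ is sparse. For dense $U$ we construct an extension that nearly preserves the likelihood ratio across each edge. Example~\ref{ex:layers} suggests why such precision is needed: raising the value $1/\log m$ to $1/2$ there multiplies $\calE(f,\log f)$ by an unbounded factor.

\subsection{Auxiliary lemmas}

For $a,b\ge0$ and $t\ge1$ let
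\begin{align*}
 h(a,b)&=(\sqrt a-\sqrt b)^2, & \varphi(a,b)&=a\log(a/b)-a+b,\\
 \Psi(a,b)&=(a-b)\log(a/b), & \ell_t(a,b)&=a\log_+\bigl(a/(tb)\bigr),
\end{align*}
with the usual conventions at zero. When the arguments are vectors, we sum over the coordinates. These four functions are jointly convex and homogeneous of degree one. Hence they do not increase when two measures are replaced by their images under the same map (\emph{data processing}).

We will use the elementary inequalities
\begin{equation}\label{eq:elem1}
 h\le\varphi\le\Psi,\qquad \ell_e\le\varphi\le C(h+\ell_{8e}),
\end{equation}
and, for numbers $a,b$,
\begin{equation}\label{eq:elem2}
 c\,\varphi(a,b)\le h(a,b)\log(e+a/b)\le C\varphi(a,b).
\end{equation}
If $\max(a/b,b/a)\ge L\ge2$, then
\begin{equation}\label{eq:elem3}
 \max(a,b)\le Ch(a,b),\qquad \max(a,b)\le 2\Psi(a,b)/\log L.
\end{equation}
If $\bar a$ is the average of $a_1,\dots,a_N$, then for every $q$,
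\begin{equation}\label{eq:centre}
 \sum_j\varphi(a_j,q)=\sum_j\varphi(a_j,\bar a)+N\varphi(\bar a,q).
\end{equation}
Finally, since $\rho\le2\lambda$, every real function $f$ on $V$ with average $\bar f$ satisfies
\begin{equation}\label{eq:Poincare}
 \rho\sum_x(f(x)-\bar f)^2\le\sum_{x,y}c_{xy}(f(x)-f(y))^2.
\end{equation}

The three lemmas below are proved in Appendix~\ref{app}. The first says that large logarithms in \eqref{eq:mLSI} may be truncated. It is a variant of the regularization argument of \cite{TY,STY}.

\begin{lemma}\label{L:trunc}
Let $\psi(a,b)=h(a,b)+\min\{Ra,\ell_{e^5}(a,b)\}$. Then $\psi\le CRh$, and for every $f\colon V\to[0,\infty)$,
\[
 \rho\sum_x\varphi(f(x),\bar f)\le C\sum_{x,y}c_{xy}\psi(f(x),f(y)).
\]
\end{lemma}

We will apply \eqref{eq:Poincare} and Lemma~\ref{L:trunc} coordinatewise to vector-valued functions.

Until the end of Section~\ref{sec:energy} we fix a strictly positive probability measure $\nu$ on $\mathfrak S$. Let $\nu^{xy}(\sigma)=\nu(\sigma^{xy})$ and
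\[
 D(x,y)=h(\nu,\nu^{xy}),\qquad J(x,y)=\Psi(\nu,\nu^{xy}),
\]
\[
 J_x=\sum_yP(x,y)J(x,y),\qquad \calJ=\sum_{x,y}c_{xy}J(x,y)=\sum_xc_xJ_x .
\]
Thus $D\le J$. For $f=\nu/\pi$ we have $\Ent_\pi(f)=\varphi(\nu,\pi)$ and $\calE^{\IP}(f,\log f)=\calJ/4$. Our goal is therefore
\begin{equation}\label{eq:goal}
 \varphi(\nu,\pi)\le C\frac{R}{\log(2d)}\,\frac{\calJ}{\rho}.
\end{equation}

The octopus inequality \cite[Theorem~2.3]{CLR}, applied to $\sqrt\nu$, states that for every $z\in V$ and every probability vector $q$ on $V\setminus\{z\}$,
\begin{equation}\label{eq:octopus}
 \frac12\sum_{x,y}q_xq_yD(x,y)\le\sum_xq_xD(z,x).
\end{equation}
Optimizing over $q$ supported on two points shows that $\sqrt D$ satisfies the triangle inequality.

\begin{lemma}\label{L:ext}
Let $\emptyset\ne U\subseteq V$. Every map $g\colon U\to[0,\infty)^N$ with $|g(x)-g(y)|^2\le D(x,y)$, where $|\cdot|$ is the Euclidean norm, extends to a map $V\to[0,\infty)^N$ with the same property.
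\end{lemma}

A \emph{$u$-random set} contains each vertex independently with probability $u$. We write $\EE_u$ for the expectation over a $u$-random set $U$. Quantities indexed by the empty set are taken to be zero. Let
\[
 \gamma=\min_{\emptyset\ne A\subsetneq V}\ \sum_{x\in A,\,y\notin A}c_{xy}.
\]
Applying Lemma~\ref{L:trunc} to indicators of sets with at most $n/2$ elements, we get
\begin{equation}\label{eq:cut}
 \min_xc_x\ge\gamma\ge c\rho\log(2n)/R\ge c\rho.
\end{equation}
The last lemma says that a function which is regular with respect to $D$ cannot concentrate on a sparse random set, even if it depends on this set.

\begin{lemma}\label{L:sample}
Let $A_0\ge1$ and $A,B\ge0$. Suppose that for every nonempty $U\subseteq V$ a function $F_U\colon V\to[0,\infty)$ satisfies $\sum_{x\in V}F_U(x)\le B$ and $F_U(x)\le A_0F_U(y)+AD(x,y)$ for all $x,y\in V$. Then for $u\in(0,1]$,
\[
 \EE_u\sum_{x\in U}F_U(x)\le Cu^{1/5}\bigl(A_0B+A\calJ/\gamma\bigr).
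\]
\end{lemma}

\subsection{One-particle marginals}

We write $T+s$ and $T-s$ for $T\cup\{s\}$ and $T\setminus\{s\}$. For nonempty $T\subseteq V$ let $\Omega_T$ be the set of pairs $(i,\eta)$, where $\eta\colon V\setminus T\to[n]$ is injective and $i\in[n]$ is not in its range. For $x\in T$ define a strictly positive probability measure on $\Omega_T$ by
\[
 p_T^x(i,\eta)=\nu\bigl(\sigma_x=i,\ \sigma|_{V\setminus T}=\eta\bigr).
\]
For fixed $(i,\eta)$, the function $x\mapsto p^x_T(i,\eta)$ is proportional to the conditional law of the position of particle $i$, given the labels outside $T$.

For probability vectors $X,Y$ on $T$ put
\[
 p_T^X=\sum_xX(x)p_T^x,\qquad r_T(X,Y)=p_T^X/p_T^Y .
\]
Let also $D(X,Y)=\sum_{x,y}X(x)Y(y)D(x,y)$, and define $J(X,Y)$ in the same way. In this notation a vertex stands for the Dirac mass at it, and a set stands for the uniform distribution on it.

If $x,y\in T$, then $p^x_T$ and $p^y_T$ are the images of $\nu$ and $\nu^{xy}$ under the same map. Data processing and convexity give
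\begin{equation}\label{eq:marg}
 h(p_T^X,p_T^Y)\le D(X,Y),\qquad \Psi(p_T^X,p_T^Y)\le J(X,Y).
\end{equation}
For $T\subseteq T'$, restriction of $\eta$ maps $\Omega_T$ onto $\Omega_{T'}$ and carries $p_T^X$ to $p_{T'}^X$. We use this map to regard functions and events on $\Omega_{T'}$ as defined on $\Omega_T$.

Set
\[
 H_U=\sum_{x\in U}\varphi(p_U^x,p_U^U),\qquad Q_U=\sum_{x\in U}h(p_U^x,p_U^U).
\]

\begin{proposition}\label{P:crude}
We have
\begin{equation}\label{eq:chain}
 \varphi(\nu,\pi)=\int_0^1\EE_uH_U\,\frac{du}u .
\end{equation}
Moreover, $H_U\le CR\calJ/\rho$ for every $U$, and for $u\in(0,1]$,
\[
 \EE_uH_U\le Cu^{1/5}R\calJ/\rho,\qquad \EE_uQ_U\le Cu^{1/5}\calJ/\rho.
\]
\end{proposition}

\begin{proof}
Note that $p_U^U(i,\eta)=\nu(\sigma|_{V\setminus U}=\eta)/|U|$. Hence $\varphi(p^x_U,p^U_U)$ is the conditional relative entropy of $\sigma_x$ given $\sigma|_{V\setminus U}$, under $\nu$ with respect to $\pi$. The chain rule, averaged over all orderings of $V$, gives $\varphi(\nu,\pi)=\sum_{k=1}^nk^{-1}\EE(H_U\mid |U|=k)$. This is \eqref{eq:chain}, because $\int_0^1\binom nku^{k-1}(1-u)^{n-k}\,du=1/k$.

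By \eqref{eq:marg} and Lemma~\ref{L:ext}, the map $x\mapsto\sqrt{p_U^x}$ has an extension $g_U\colon V\to[0,\infty)^{\Omega_U}$ such that
\begin{equation}\label{eq:gU}
 |g_U(x)-g_U(y)|^2\le D(x,y),\qquad x,y\in V.
\end{equation}
We keep this notation for later use. Let $q=\frac1n\sum_{x\in V}g_U(x)^2$, with squares taken coordinatewise, and let $F_U(x)=\varphi(g_U(x)^2,q)$. By \eqref{eq:centre} and Lemma~\ref{L:trunc},
\[
 H_U\le\sum_{x\in U}F_U(x)\le\sum_{x\in V}F_U(x)\le CR\calJ/\rho .
\]
For numbers $a,b,q$ with $a\le nq$ we have $\varphi(a,q)\le C\varphi(b,q)+C\log(2n)h(a,b)$. Indeed, if $a\le4\max(b,q)$, this follows from \eqref{eq:elem2} and $h(a,q)\le2h(a,b)+2h(b,q)$. Otherwise $h(a,q)\le a\le4h(a,b)$, and \eqref{eq:elem2} applies again. So we can use Lemma~\ref{L:sample} with $A=C\log(2n)$. Together with \eqref{eq:cut} it gives the bound on $\EE_uH_U$.

For the last bound take $F_U(x)=|g_U(x)-\bar g_U|^2$, where $\bar g_U$ is the average over $V$. By convexity,
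\[
 Q_U\le\frac1{|U|}\sum_{x,y\in U}|g_U(x)-g_U(y)|^2\le2\sum_{x\in U}F_U(x).
\]
By \eqref{eq:Poincare}, Lemma~\ref{L:sample} applies with $A_0=A=2$ and $B=\calJ/\rho$.
\end{proof}

\subsection{An extension which preserves likelihood ratios}\label{sec:construction}

Put $K=d^{1/20}$. If $K<10$, then \eqref{eq:goal} already follows from Proposition~\ref{P:crude}. We therefore assume that $K\ge10$.

Fix $v\in[1/K,1/2]$. Let $U'$ and $W$ be independent $v$-random sets and let $U=U'\cup W$. Whenever $P(z,W)=\sum_{x\in W}P(z,x)$ is positive, let $X_z$ be $P(z,\cdot)$ conditioned on $W$. Call $z$ \emph{good} if $P(z,W)\ge v/2$. Since $\Var P(z,W)\le v/d$,
\begin{equation}\label{eq:bad}
 \PP(z\text{ is not good})\le 4/(vd).
\end{equation}
Put $J_z^W=J(z,X_z)$ if $P(z,W)\ge v/4$, and $J_z^W=0$ otherwise. Then
\begin{equation}\label{eq:JW}
 J_z^W\le4J_z/v,\qquad \EE J_z^W\le4J_z .
\end{equation}

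For every $z\in V$ define a measure on $\Omega_U$ by
\begin{equation}\label{eq:ext}
 \tp^{\,z}=\begin{cases} r_{U+z}(z,X_z)\,p_U^{X_z}&\text{if $z$ is good},\\ g_U(z)^2&\text{otherwise.}\end{cases}
\end{equation}
For $z\in U$ this is $p_U^z$. For a good revealed vertex $z$, we forget the label at $z$ and compute the odds that the particle is at $z$ rather than at a neighbour drawn from $X_z$. We then multiply these odds by the likelihood of such a neighbour, computed with all the revealed labels. Forgetting one label in this way is in the spirit of the cavity method.

If $z$ is good, then the image of $\tp^{\,z}$ in $\Omega_{U+z}$ is $p_{U+z}^z$. Moreover, by homogeneity and \eqref{eq:marg},
\begin{equation}\label{eq:close}
 h(\tp^{\,z},p_U^{X_z})\le\varphi(\tp^{\,z},p_U^{X_z})=\varphi(p^z_{U+z},p^{X_z}_{U+z})\le J_z^W .
\end{equation}
The following estimate, proved in Section~\ref{sec:energy}, is the main step.

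\begin{proposition}\label{P:energy}
For every $v\in[1/K,1/2]$,
\[
 \EE\sum_{z,w}c_{zw}\psi(\tp^{\,z},\tp^{\,w})\le C\frac R{\log K}\,\calJ .
\]
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:main}}

Fix $u\in[2/K,1]$ and use the above construction with $v=u/2$. The set $U$ is $(2v-v^2)$-random, so by adding vertices independently we can enlarge it to a $u$-random set $T$. Given $T$, each of its points belongs to $U'$ with probability $1/2$. With $L_z=\ell_{8e}(p_T^z,p_T^T)$, inequality \eqref{eq:elem1} gives
\begin{equation}\label{eq:split}
 \EE H_T\le C\,\EE Q_T+C\,\EE\sum_{z\in U'}L_z .
\end{equation}

Let $Z$ be the set of good vertices in $U'$, and let $\mathcal G$ be the event that $|T|\le2un$, $|U'|\ge3vn/4$, and $|U'\setminus Z|\le vn/4$. Chebyshev's and Markov's inequalities, \eqref{eq:bad}, and $d\le n$ give $\PP(\mathcal G^c)\le C/(vd)$. Since $\sum_{z\in T}L_z\le H_T\le CR\calJ/\rho$, the event $\mathcal G^c$ contributes at most $CR\calJ/(vd\rho)$ to the last term of \eqref{eq:split}.

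On $\mathcal G$ we have $|U'|\ge|Z|\ge|T|/8$, so $8p_T^T$ dominates both $p_T^{U'}$ and $p_T^Z$. By \eqref{eq:elem1} and data processing, for $z\in U'$,
\begin{equation}\label{eq:two}
 L_z\le\varphi(p^z_{U'},p^{U'}_{U'})\qquad\text{and}\qquad L_z\le\varphi(p_U^z,p_U^Z).
\end{equation}
We use the first bound for $z\notin Z$. Goodness depends only on $W$, which is independent of $U'$. Hence these vertices contribute at most $4(vd)^{-1}\EE H_{U'}\le CR\calJ/(vd\rho)$.

For $z\in Z$ we use the second bound. Let $\bar X$ be the average of $X_z$ over all good $z\in V$; it depends only on $W$. The event $\{z\in U'\}$ is independent of the pair $(W,U+z)$. Using \eqref{eq:centre}, this independence, and data processing, we get
\begin{align*}
 \EE\sum_{z\in Z}\varphi(p_U^z,p_U^Z)&\le\EE\sum_{z\in Z}\varphi(p_U^z,p_U^{\bar X})\\
 &=v\,\EE\sum_{z\text{ good}}\varphi(p_{U+z}^z,p_{U+z}^{\bar X})
 \le v\,\EE\sum_{z\text{ good}}\varphi(\tp^{\,z},p_U^{\bar X}).
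\end{align*}
Split the last sum according to \eqref{eq:centre}. The first part is at most $\sum_{z\in V}\varphi(\tp^{\,z},q)$, where $q=\frac1n\sum_{z\in V}\tp^{\,z}$. By convexity, the second part is at most $\sum_{z\text{ good}}\varphi(\tp^{\,z},p_U^{X_z})$. Lemma~\ref{L:trunc} and \eqref{eq:close} therefore give
\[
 \sum_{z\text{ good}}\varphi(\tp^{\,z},p_U^{\bar X})\le\frac C\rho\sum_{z,w}c_{zw}\psi(\tp^{\,z},\tp^{\,w})+\sum_zJ_z^W .
\]
By Proposition~\ref{P:energy}, \eqref{eq:JW}, and \eqref{eq:cut}, the expectation of the right-hand side is at most $CR\calJ/(\rho\log K)$.

Inserting these estimates and the bound on $\EE Q_T$ into \eqref{eq:split}, we obtain
\[
 \EE H_T\le C\Bigl(u^{1/5}+\frac{uR}{\log K}+\frac R{ud}\Bigr)\frac\calJ\rho,\qquad 2/K\le u\le1 .
\]
For $u<2/K$ we use Proposition~\ref{P:crude}. Then \eqref{eq:chain} yields
\[
 \varphi(\nu,\pi)\le C\Bigl(\frac R{K^{1/5}}+1+\frac R{\log K}+\frac{RK}d\Bigr)\frac\calJ\rho ,
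\]
which implies \eqref{eq:goal}. \qed

\begin{remark}
Theorem~\ref{thm:main} gives $\rho_0^{\IP}\ge c\varepsilon\rho_0^{\RW}$ whenever $d\ge\min(d_+,n)^\varepsilon$. We do not know whether $\rho_0^{\IP}\ge c\rho_0^{\RW}$ holds for arbitrary conductances. The construction \eqref{eq:ext} needs every vertex to have many neighbours.
\end{remark}

\section{The energy of the extension}\label{sec:energy}

We keep the notation of Section~\ref{sec:construction}; in particular $vd\ge K^{19}$. To prove Proposition~\ref{P:energy} we will show that revealing the labels at the ends of an edge seldom changes the odds which enter \eqref{eq:ext}.

\subsection{The influence of one label}

Let $X,Y$ be probability vectors on $T$, and let $s\in T$ lie outside their supports. Define
\begin{equation}\label{eq:I}
\begin{split}
 I_T(X,Y;s)&=h(p^X_{T-s},p^Y_{T-s})-h(p_T^X,p_T^Y)\\
 &=\sum_{\Omega_{T-s}}\sqrt{p_T^Xp_T^Y}\,\Bigl(\sqrt{p^X_{T-s}/p^X_T}-\sqrt{p^Y_{T-s}/p^Y_T}\Bigr)^2 .
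\end{split}
\end{equation}
The second equality follows by expanding the squares. Thus $0\le I_T(X,Y;s)\le D(X,Y)$, and
\begin{equation}\label{eq:jump}
 \sum_{\{r_{T-s}(X,Y)>e\,r_T(X,Y)\}}\sqrt{p_T^Xp_T^Y}\;\frac{p^X_{T-s}}{p^X_T}\le CI_T(X,Y;s).
\end{equation}

The next lemma says that a typical neighbour of a given vertex has a small influence. It is a relative of the pinning lemma of Montanari \cite{Mon} and Raghavendra--Tan \cite{RT}. For us it is essential that the bound is proportional to $D(X,Y)$.

\begin{lemma}\label{L:infl}
Let $A$ be a $v'$-random set, where $v\le v'\le3/4$. Let $F_0\subseteq F\subseteq V$ be fixed sets with $|F\setminus F_0|\le2$, and let $X,Y$ be fixed probability vectors on $F_0$. Then for every $y\in V$,
\[
 \sum_{s\notin F_0}P(y,s)\,\EE I_{(A\cup F)+s}(X,Y;s)\le CK^{-9}D(X,Y).
\]
\end{lemma}

\begin{proof}
The terms with $s\in F$ contribute at most $2D(X,Y)/d$. Let $\Phi=h(p^X_{A\cup F},p^Y_{A\cup F})$, so that $0\le\Phi\le D(X,Y)$. For $s\notin F$,
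\[
 \EE I_{(A\cup F)+s}(X,Y;s)=-\frac{\Cov(\Phi,\ind{\{s\in A\}})}{v'(1-v')}.
\]
Since $\Var P(y,A\setminus F)\le v'(1-v')/d$, the Cauchy--Schwarz inequality bounds the sum of these terms by $D(X,Y)\,(v'(1-v')d)^{-1/2}$.
\end{proof}

We will also need to control the label at one \emph{prescribed} vertex $s$. To do so we move it to a typical neighbour $s'$. The error is again expressed by influences, with the roles of the two particles exchanged.

\begin{lemma}\label{L:square}
Let $X,Y$ be probability vectors on $S$, let $s\ne s'$ be points of $S$ outside their supports, and let $L\ge1$. Let $E$ be the set of those $(i,\eta)\in\Omega_{S-s}$ at which
\[
 r_{S-s}(X,Y)>e\,r_S(X,Y),\qquad r_S(X,Y)\le L,\qquad r_S(s,s')(\eta_s,\eta|_{V\setminus S})\le L .
\]
Then
\[
 p^X_{S-s}(E)\le CL^{3/2}\Bigl(I_S(X,Y;s')+\sum_x(X(x)+Y(x))I_S(s,s';x)\Bigr).
\]
\end{lemma}

\begin{proof}
Identify both $\Omega_{S-s}$ and $\Omega_{S-s'}$ with the set of triples $(i,j,\xi)$. Here $\xi$ lists the labels outside $S$, and $j$ is the label at $s$, respectively at $s'$. For $M\in\{X,Y\}$ and $t\in\{s,s'\}$ put
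\[
 a_M=\sqrt{p_S^M(i,\xi)},\qquad b_t=\sqrt{p_S^t(j,\xi)},\qquad \Theta_{M,t}=\frac{\sqrt{p^M_{S-t}(i,j,\xi)}}{a_Mb_t}.
\]
By \eqref{eq:I},
\[
 \sum a_Xa_Yb_{s'}^2(\Theta_{X,s'}-\Theta_{Y,s'})^2=I_S(X,Y;s').
\]
The same computation, with $i$ and $j$ interchanged, gives
\[
 \sum a_M^2b_sb_{s'}(\Theta_{M,s}-\Theta_{M,s'})^2=h(p^M_{S-s},p^M_{S-s'})-h(p_S^s,p_S^{s'})\le\sum_xM(x)I_S(s,s';x).
\]
The last step uses convexity and the fact that $p^x_{S-t}$ and $p^t_{S-x}$ both describe the law of $(\sigma_x,\sigma_t,\sigma|_{V\setminus S})$.

On $E$ we have $\Theta_{X,s}^2>e\,\Theta_{Y,s}^2$, so $p^X_{S-s}\le Ca_X^2b_s^2(\Theta_{X,s}-\Theta_{Y,s})^2$. Write
\[
 \Theta_{X,s}-\Theta_{Y,s}=(\Theta_{X,s}-\Theta_{X,s'})+(\Theta_{X,s'}-\Theta_{Y,s'})+(\Theta_{Y,s'}-\Theta_{Y,s}).
\]
On $E$ we also have $a_X^2\le La_Y^2$ and $b_s^2\le Lb_{s'}^2$. Hence $a_X^2b_s^2$ is at most $L^{3/2}$ times each of the three weights $a_X^2b_sb_{s'}$, $a_Xa_Yb_{s'}^2$, $a_Y^2b_sb_{s'}$, and the lemma follows.
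\end{proof}

\subsection{A change of measure}

For good $z$ define the measure
\[
 q^z=\tp^{\,z}\,\ind{\{r_{U+z}(z,X_z)\le eK\}} .
\]
Clearly $q^z\le eKp_U^{X_z}$. The factor $K$ is harmless when it multiplies an influence. It is not acceptable for the event that the third condition of Lemma~\ref{L:square} fails. This event depends only on the revealed labels, and for such events the factor can be avoided.

\begin{lemma}\label{L:change}
For every $z\in V$ there is a nonnegative function $\calV_z$ of $(U',W)$, with $\EE\calV_z\le CJ_z/\log K$, which has the following property. If $z$ is good and $B\subseteq\Omega_U$ depends only on $\eta$, then
\[
 q^z(B)\le2\nu(B)+\calV_z ,
\]
where on the right $B$ is regarded as an event concerning $\sigma|_{V\setminus U}$.
\end{lemma}

\begin{proof}
Set $\calV_z=0$ if $z$ is not good. For good $z$ write
\[
 S=U+z,\qquad X=X_z,\qquad G=\{r_S(z,X)\le eK\},\qquad \omega=r_S(z,X)\ind G .
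\]
Consider the following functions of $\sigma\in\mathfrak S$:
\[
 \omega_x=\omega(\sigma_x,\sigma|_{V\setminus S}),\qquad \Lambda=\sum_xX(x)\omega_x,\qquad \chi=\ind G(\sigma_z,\sigma|_{V\setminus S}).
\]
Norms below are taken in $L_2(\nu)$. We have $q^z(B)=\nu(\Lambda\ind B)$ and $\Lambda\le2+(\Lambda-1)^2$. So we may take $\calV_z=\|\Lambda-1\|^2$, and it remains to bound its expectation.

By \eqref{eq:elem3} and \eqref{eq:marg},
\begin{equation}\label{eq:apriori}
 \|1-\chi\|^2\le\frac{2J_z^W}{\log K},\qquad \sum_xX(x)\|\omega_x-1\|^2=\sum_{\Omega_S}p_S^X(\omega-1)^2\le CKJ_z^W .
\end{equation}
Since $(\Lambda-1)^2\le(1-\chi)^2+2(\Lambda-1)(\Lambda-\chi)$,
\begin{equation}\label{eq:V}
 \calV_z\le\|1-\chi\|^2+2\sum_xX(x)\,\nu\bigl((\omega_x-1)(\Lambda-\chi)\bigr).
\end{equation}

We first remove the diagonal terms. All atoms of $X$ are at most $\delta=2/(vd)$. Let $X^x$ be $X$ conditioned on $V\setminus\{x\}$, and let $\Lambda^x=\sum_yX^x(y)\omega_y$. Then $|\Lambda-\Lambda^x|\le2\delta|\omega_x-\Lambda|$. By \eqref{eq:apriori}, replacing $\Lambda$ by $\Lambda^x$ changes the right-hand side of \eqref{eq:V} by at most $C\delta KJ_z^W$.

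Fix $x$ in the support of $X$ and consider the measures $a=\omega\,p^{X^x}_{S-x}$ and $b=\ind G\,p^z_{S-x}$ on $\Omega_{S-x}$. The function $\omega_x$ depends only on the labels outside $S-x$. Hence, by the Cauchy--Schwarz inequality and $\omega\le eK$,
\begin{equation}\label{eq:CS}
\begin{split}
 \nu\bigl((\omega_x-1)(\Lambda^x-\chi)\bigr)&=\sum_{\Omega_{S-x}}(\omega_x-1)(a-b)\le C\|\omega_x-1\|\sqrt{Kh(a,b)}\\
 &\le K^{-2}\|\omega_x-1\|^2+CK^3h(a,b).
\end{split}
\end{equation}
Write $m=p_S^X$ and $m'=p_S^{X^x}$. Then
\[
 a=\omega m'\cdot p^{X^x}_{S-x}/p_S^{X^x},\qquad b=\omega m\cdot p^z_{S-x}/p^z_S .
\]
Compare $a$ and $b$ with the measures obtained by replacing $m'$ and $m$ by $\min(m,m')$. Since $\omega\min(m,m')\le\sqrt{eKp_S^zm'}$, the triangle inequality and \eqref{eq:I} give
\[
 h(a,b)\le CK\bigl(h(m,m')+I_S(z,X^x;x)\bigr).
\]
By convexity $h(m,m')\le\delta D(x,X^x)$, and the average of this over $x$ with weights $X(x)$ is at most $C\delta J_z^W$. Combining these bounds with \eqref{eq:apriori}--\eqref{eq:CS}, we obtain
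\begin{equation}\label{eq:Vfinal}
 \calV_z\le\frac{CJ_z^W}{\log K}+CK^4\sum_xX(x)I_S(z,X^x;x).
\end{equation}

We have $X(x)\le2v^{-1}P(z,x)\ind{\{x\in W\}}$. Moreover, $X^x$ is the vector $X_z$ built from $W-x$, and $P(z,W-x)\ge v/4$. For every function $F$,
\[
 \EE\ind{\{x\in W\}}F(W-x)=\frac v{1-v}\,\EE\ind{\{x\notin W\}}F(W).
\]
So the expectation of the sum in \eqref{eq:Vfinal}, restricted to the event that $z$ is good, is at most
\[
 4\,\EE\ind{\{P(z,W)\ge v/4\}}\sum_{x\notin W}P(z,x)I_{U+z+x}(z,X_z;x)\le CK^{-9}\EE J_z^W .
\]
Here we applied Lemma~\ref{L:infl} conditionally on $W$, with $A=U'$ and $F=F_0=W+z$. Now \eqref{eq:JW} ends the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{P:energy}}

Put $J_{zw}=J_z+J(z,w)+J_w$, so that $\sum_{z,w}c_{zw}J_{zw}=3\calJ$.

\smallskip\emph{Step 1: the Hellinger term and irregular edges.}
For good $z$, convexity and \eqref{eq:gU} give $h(p_U^{X_z},g_U(z)^2)\le J_z^W$. With \eqref{eq:close} this shows that $h(\tp^{\,z},g_U(z)^2)\le4J_z^W$ for every $z$. Thus
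\begin{equation}\label{eq:hell}
 h(\tp^{\,z},\tp^{\,w})\le C\bigl(J_z^W+J(z,w)+J_w^W\bigr),
\end{equation}
and the term $h$ in the definition of $\psi$ contributes at most $C\calJ$.

Call an edge $(z,w)$ \emph{regular} if each of its endpoints $s$ is good and satisfies $P(s,U'\setminus W)\ge v/4$. By Chebyshev's inequality this fails with probability at most $C/(vd)$. By $\psi\le CRh$, \eqref{eq:hell}, and \eqref{eq:JW}, the irregular edges contribute at most $CR\calJ/(v^2d)\le CR\calJ/\log K$.

\smallskip\emph{Step 2: five exceptional events.}
Let $(z,w)$ be regular and put $T=U+z+w$. On $\Omega_U$ we have
\begin{align*}
 \tp^{\,z}/\tp^{\,w}&=r_{U+z}(z,X_z)\;r_U(X_z,X_w)\;r_{U+w}(X_w,w),\\
 r_T(z,w)&=r_T(z,X_z)\;r_T(X_z,X_w)\;r_T(X_w,w).
\end{align*}
Consider the events
\begin{align*}
 A_0&=\bigl\{\max\bigl(r_T(z,X_z),\,r_T(X_z,z),\,r_T(z,w),\,r_T(w,X_w)\bigr)>K\bigr\},\\
 A_1&=\{r_{U+z}(z,X_z)>e\,r_T(z,X_z)\},\\
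 A_2&=\{r_{U+z}(X_z,X_w)>e\,r_T(X_z,X_w)\},\\
 A_3&=\{r_U(X_z,X_w)>e\,r_{U+z}(X_z,X_w)\},\\
 A_4&=\{r_{U+w}(X_w,w)>e\,r_T(X_w,w)\}.
\end{align*}
Note that $A_1,A_2$ are empty if $w\in U$, and $A_3,A_4$ are empty if $z\in U$. Let $A_k'=A_k\setminus\bigcup_{j<k}A_j$.

Outside these events $\tp^{\,z}/\tp^{\,w}\le e^4r_T(z,w)$. The image of $\tp^{\,z}$ in $\Omega_T$ is $p_T^z$, and therefore
\[
 \psi(\tp^{\,z},\tp^{\,w})-h(\tp^{\,z},\tp^{\,w})\le\ell_e(p_T^z,p_T^w)+R\sum_{k=0}^4\tp^{\,z}(A_k').
\]
The first term on the right is at most $J(z,w)$. It remains to prove that
\begin{equation}\label{eq:remain}
 \sum_{z,w}c_{zw}\,\EE\ind{\{(z,w)\text{ regular}\}}\,\tp^{\,z}(A_k')\le C\calJ/\log K,\qquad k=0,\dots,4 .
\end{equation}

\smallskip\emph{Step 3: the event $A_0$.}
By \eqref{eq:elem3} and \eqref{eq:marg}, the set on which one of the first three ratios exceeds $K$ has $p_T^z$-measure at most $C(J_z^W+J(z,w))/\log K$. On the rest of $A_0$ we have $p_T^z\le Kp_T^w$ and $p_T^{X_w}<p_T^w/K$. Let $X_w'$ be the vector $X_w$ built from $W+z$. On this remaining part,
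\[
 p_T^{X_w'}\le p_T^{X_w}+\frac2{vd}\,p_T^z\le\frac2K\,p_T^w .
\]
So its measure is at most $F(W+z,z)$, where for $W\ni z$ we put
\[
 F(W,z)=p^z_{U+w}\bigl(r_{U+w}(w,X_w)\ge K/2\bigr),\qquad U=U'\cup W .
\]
Since $\EE F(W+z,z)=v^{-1}\EE\ind{\{z\in W\}}F(W,z)$, for every $w$ we have
\begin{align*}
 \sum_zP(w,z)\EE F(W+z,z)&=\frac1v\,\EE\, P(w,W)\,p^{X_w}_{U+w}\bigl(r_{U+w}(w,X_w)\ge K/2\bigr)\\
 &\le\frac C{v\log K}\,\EE\, P(w,W)J(w,X_w)=\frac{CJ_w}{\log K}.
\end{align*}
This proves \eqref{eq:remain} for $k=0$.

\smallskip\emph{Step 4: the events $A_1$ and $A_4$.}
Outside $A_0$ we have $p_T^z\le(Kp_T^zp_T^{X_z})^{1/2}$. Hence \eqref{eq:jump} gives
\[
 \tp^{\,z}(A_1')=p^z_{U+z}(A_1')\le C\sqrt K\,\ind{\{w\notin W\}}I_T(z,X_z;w).
\]
On $A_4'$ we have
\[
 \tp^{\,z}=r_{U+z}(z,X_z)\,r_U(X_z,X_w)\,p_U^{X_w}\le e^3p_T^z\,\frac{p_U^{X_w}}{p_T^{X_w}}\le e^3K^{3/2}\sqrt{p_T^wp_T^{X_w}}\;\frac{p_U^{X_w}}{p_T^{X_w}} .
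\]
Passing to the image in $\Omega_{U+w}$ and using \eqref{eq:jump} again, we get
\[
 \tp^{\,z}(A_4')\le CK^{3/2}\,\ind{\{z\notin W\}}I_T(X_w,w;z).
\]
Average the first bound over $w$ with weights $P(z,w)$, and the second over $z$ with weights $P(w,z)$. By Lemma~\ref{L:infl}, applied conditionally on $W$, the expectations are at most $CK^{-7}J_z$ and $CK^{-7}J_w$. This proves \eqref{eq:remain} for $k=1,4$.

\smallskip\emph{Step 5: the events $A_2$ and $A_3$.}
Let $s=w$ if $k=2$, and $s=z$ if $k=3$. Put $S=U+z+s$. We may assume that $s\notin U$. In both cases
\[
 A_k'\subseteq\bigl\{r_{S-s}(X_z,X_w)>e\,r_S(X_z,X_w),\quad r_S(X_z,X_w)\le eK^3\bigr\},
\]
and $\tp^{\,z}=q^z$ on $A_k'$. For $s'\in U'\setminus W$ let
\[
 B_{s'}=\bigl\{(i,\eta)\in\Omega_U\colon r_S(s,s')(\eta_s,\eta|_{V\setminus S})>K\bigr\}.
\]
This event depends only on $\eta$, and $\nu(B_{s'})\le2J(s,s')/\log K$ by \eqref{eq:elem3} and \eqref{eq:marg}. We apply Lemma~\ref{L:change} to $B_{s'}$. On $A_k'\setminus B_{s'}$ we use $q^z\le eKp_U^{X_z}$ and Lemma~\ref{L:square} with $L=eK^3$. This gives
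\begin{multline*}
 \tp^{\,z}(A_k')\le\calV_z+\frac{4J(s,s')}{\log K}+CK^6I_S(X_z,X_w;s')\\
 +CK^6\sum_x(X_z(x)+X_w(x))I_S(s,s';x).
\end{multline*}
Average this over $s'$ with respect to $P(s,\cdot)$ conditioned on $U'\setminus W$. By regularity, the weights are at most $4v^{-1}P(s,s')\ind{\{s'\in U'\setminus W\}}$. We now take expectations over the event that the edge is regular.

The first two terms give at most $CJ_{zw}/\log K$.

In the third term write $S=S+s'$ and drop the condition $s'\in U'$. Apply Lemma~\ref{L:infl} conditionally on $W$, with $A=U'$, $F_0=W$, and $F=W+z+s$. Since $D(X_z,X_w)\le3(J_z^W+J(z,w)+J_w^W)$, this term gives at most $CK^{-3}v^{-1}J_{zw}$.

In the fourth term we have $x\in W$, so $S=S+s'+x$. This term gives at most
\[
 \frac{CK^6}{v^2}\sum_{s'}P(s,s')\sum_{x\ne s,s'}\bigl(P(z,x)+P(w,x)\bigr)\,\EE I_{S+s'+x}(s,s';x).
\]
By Lemma~\ref{L:infl} with $A=U$, $F_0=\{s,s'\}$, and $F=\{z,s,s'\}$, this is at most $CK^{-3}v^{-2}J_s$.

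Since $v\ge1/K$, we obtain \eqref{eq:remain} for $k=2,3$. This ends the proof of Proposition~\ref{P:energy}, and hence of Theorem~\ref{thm:main}. \qed

\section{Applications}\label{sec:applications}

In this section the graph is regular and all its edges have the same conductance. For other graphs the lower bounds hold with $\rho_0^{\RW}\log(2d)/R$ in place of $\rho_0^{\RW}$.

\subsection{Entropy decay, Beckner inequalities and moment estimates}

For $p\in(1,2]$ let $\alpha_p^{\IP}$ be the optimal constant in the Beckner inequality
\[
 \alpha_p\bigl(\pi(f^p)-\pi(f)^p\bigr)\le\frac p2\,\calE^{\IP}(f,f^{p-1}),\qquad f\ge0 .
\]

\begin{corollary}\label{C:moments}
Let $\nu_t$ be the law of the interchange process at time $t$. For every initial law,
\[
 \Ent_\pi(\nu_t/\pi)\le e^{-c\rho_0^{\RW}t}\Ent_\pi(\nu_0/\pi).
\]
Moreover, $c\rho_0^{\RW}\le\inf_p\alpha_p^{\IP}\le\rho_0^{\RW}/2$. For a uniform $\sigma\in\mathfrak S$, every $f\colon\mathfrak S\to\mathbb R$, and every $r\ge2$,
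\[
 \|(f(\sigma)-\EE f(\sigma))_+\|_r\le C\sqrt{\frac r{\rho_0^{\RW}}}\;\Bigl\|\Bigl(\sum_{x,y}c_{xy}(f(\sigma)-f(\sigma^{xy}))_+^2\Bigr)^{1/2}\Bigr\|_r .
\]
\end{corollary}

\begin{proof}
The first estimate is the standard reformulation of \eqref{eq:mLSI}, see \cite{BT}. By \cite[Theorem~2.1 and Corollary~2.2]{APS}, every reversible chain satisfies $\rho_0/6\le\inf_p\alpha_p\le\rho_0/2$. By \cite[Proposition~3.1]{APS}, the moment estimate holds with $\inf_p\alpha_p^{\IP}$ in place of $\rho_0^{\RW}$. It remains to use Theorem~\ref{thm:intro}.
\end{proof}

For the complete graph this is, up to the value of the constant, the moment estimate for random permutations obtained in \cite[Section~4.4]{APS}.

\subsection{Coloured exclusion processes}

Let $\kappa=(\kappa_1,\dots,\kappa_L)$, $L\ge2$, be positive integers with sum $n$. Divide the labels into colour classes of sizes $\kappa_1,\dots,\kappa_L$ and record only the colours. The resulting projection of the interchange process is the \emph{coloured exclusion process}. Let $\rho_0(\kappa)$ be its modified log-Sobolev constant. By \cite{CLR}, its spectral gap equals the spectral gap $\lambda$ of the random walk. Since $\rho_0$ does not decrease under projections, Theorem~\ref{thm:intro} gives the following.

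\begin{corollary}\label{C:colours}
For every $\kappa$ we have $c\rho_0^{\RW}\le\rho_0(\kappa)\le2\lambda$. If $\min_l\kappa_l=1$, then also $\rho_0(\kappa)\le\rho_0^{\RW}$.
\end{corollary}

The last bound can fail by an unbounded factor for other $\kappa$. Take the graph of Example~\ref{ex:layers} and $\kappa=(n/2,n/2)$. By Lee and Yau \cite[Theorem~5]{LY}, this process has $\rho_1\ge c$ on the complete graph with conductances $1/n$. The comparison in Example~\ref{ex:layers} transfers this bound, so $\rho_0(\kappa)\ge c$, while $\rho_0^{\RW}\to0$ as $m\to\infty$.

This answers \cite[Question~2]{Salez} in both directions. Relative to a single particle, the choice of $\kappa$ can increase $\rho_0$ by an arbitrarily large factor, but it cannot decrease it by more than a universal one.

\subsection{Graphs of large degree}

If $\rho_0^{\RW}$ is of the order of $\lambda$, then Corollary~\ref{C:colours} determines the order of $\rho_0(\kappa)$ for all $\kappa$. In both examples below the conductances are equal to one.

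\begin{example}
The Hamming graph is the Cartesian product of $m$ copies of the complete graph on $q$ vertices. Here $\lambda=q$, and $\rho_0^{\RW}\ge q$ by Jensen's inequality and tensorization. Thus $cq\le\rho_0^{\IP}\le2q$, uniformly in $q$ and $m$. The log-Sobolev constant is at most $Cq/\log q$ already for one particle, so it cannot give this bound.
\end{example}

\begin{example}
The vertices of the Johnson graph are the $k$-element subsets of $[N]$, $0<k<N$. Two of them are adjacent if they differ by one exchange. Here $\lambda=N$ and $\rho_0^{\RW}\ge cN$, see \cite{GQ,BT}. Thus $cN\le\rho_0^{\IP}\le2N$, uniformly in $k$.
\end{example}

\appendix
\section{Auxiliary lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{L:trunc}]
The bound $\psi\le CRh$ follows from \eqref{eq:elem3}. By continuity we may assume that $f>0$. Put $\mathcal H=\sum_{x,y}c_{xy}h(f(x),f(y))$. We will construct a function $f_*\ge f$ such that
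\begin{itemize}
\item[(i)] $|\log f_*(x)-\log f_*(y)|\le2R$ along every edge;
\item[(ii)] $\rho\sum_xh(f(x),f_*(x))\le C\mathcal H$;
\item[(iii)] the sum of $c_{xy}\Psi(f_*(x),f_*(y))$ over the pairs with $f_*(x)>\max(f(x),f_*(y))$ is at most $C\mathcal H$.
\end{itemize}

Let us first see that this suffices. If $f(x)=f_*(x)>f_*(y)$ on an edge, then (i) and $f_*(y)\ge f(y)$ give $\Psi(f_*(x),f_*(y))\le C\psi(f(x),f(y))$. To check this, distinguish whether or not $f_*(x)\le e^6f_*(y)$. Next, for $a\le b$ and any $q>0$ we have $\varphi(a,q)\le C\varphi(b,q)+Ch(a,b)$. This follows by monotonicity if $a\ge q$, and from \eqref{eq:elem2} otherwise. Taking for $q$ the average of $f_*$ and using \eqref{eq:centre} and (ii), we get
\[
 \rho\sum_x\varphi(f(x),\bar f)\le C\rho\sum_x\varphi(f_*(x),q)+C\mathcal H .
\]
The lemma now follows from \eqref{eq:mLSI} for $f_*$ and (iii).

If $R=\log(2n)$, take $f_*=\max(f,\bar f)$. Then (i) is clear and the sum in (iii) is empty. For (ii), note that $h(f(x),f_*(x))\le\frac1n\sum_yh(f(x),f(y))$ and apply \eqref{eq:Poincare} to $\sqrt f$.

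If $R=\log(2d_+)$, let $t=4d_+^2$ and $f_*(x)=\max_yt^{-\dist(x,y)}f(y)$, where $\dist$ is the graph distance. Then (i) holds. Suppose that $f_*(x)>f(x)$. Choose a maximizer $x_0$ nearest to $x$, and a geodesic $x_0,x_1,\dots,x_k=x$. Then $f(x_1)<f(x_0)/t$, so $f(x_0)\le4h(f(x_0),f(x_1))$. Also $c_x\le d_+^kc_{x_0x_1}$, and at most $d_+^{k-1}$ paths of length $k$ begin with a given edge. Hence
\[
 \sum_{x\colon f_*(x)>f(x)}c_xf_*(x)\le4\mathcal H\sum_{k\ge1}d_+^{2k-1}t^{-k}\le\frac{2\mathcal H}{d_+}.
\]
With (i) this gives (iii). It also gives (ii), because \eqref{eq:Poincare} applied to the indicator of a point shows that $c_x\ge\rho/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:ext}]
This is the usual proof of Kirszbraun's theorem, with \eqref{eq:octopus} in the role of the curvature condition of \cite{LS}. It suffices to extend $g$ to one point $z\notin U$. Let $w$ range over the convex hull of $g(U)$, and let $q$ range over probability vectors on $U$. By the minimax theorem,
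\[
 \min_w\max_{x\in U}\bigl(|w-g(x)|^2-D(z,x)\bigr)=\max_q\Bigl(\frac12\sum_{x,y}q_xq_y|g(x)-g(y)|^2-\sum_xq_xD(z,x)\Bigr).
\]
The right-hand side is nonpositive by \eqref{eq:octopus}. We let $g(z)$ be a minimizer.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:sample}]
We first arrange $V$ in a short cycle. Take a minimal spanning tree of the complete graph on $V$ with edge weights $D$. If the graph $\{D\le t\}$ has $N(t)$ components, then the tree has $N(t)-1$ edges of weight greater than $t$. If $N(t)\ge2$, then $\gamma N(t)\le\sum_{x,y}c_{xy}\ind{\{D(x,y)>t\}}$. Integrating over $t$, we see that the tree has total weight at most $\calJ/\gamma$.

Following Sekanina \cite{Sek}, walk around the tree in depth-first order. Record each vertex of even depth at its first visit, and each vertex of odd depth at its last visit. Every step which starts at odd depth has a record at its beginning or at its end. So cyclically consecutive records are at most three steps apart. Use this order to identify $V$ with $\mathbb Z_n$. The walk crosses each edge twice, so the triangle inequality for $\sqrt D$ gives
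\begin{equation}\label{eq:tour}
 \sum_{x\in\mathbb Z_n}D(x,x+1)\le6\calJ/\gamma .
\end{equation}

Let $M=u^{-1/5}$. We may assume that $uM\le1/4$, since otherwise the claim is trivial. Call an arc $I\subseteq\mathbb Z_n$ \emph{crowded} if $|U\cap I|>|I|/M$. For $x\in U$ let $N_x\ge1$ be the largest cardinality of a crowded arc containing $x$. Let $F_*(x)$ be the minimum of $F_U$ over the points within cyclic distance $N_x$ of $x$.

Let $t\ge\min F_U$, and let $x\in U$ satisfy $F_*(x)>t$. The maximal arc of $\{F_U>t\}$ containing $x$ has more than $N_x$ points, so it is not crowded. Hence there are at most $|\{F_U>t\}|/M$ such points $x$. Integrating over $t$, we get
\begin{equation}\label{eq:Fstar}
 \sum_{x\in U}F_*(x)\le\frac BM+|U|\min F_U\le B\Bigl(\frac1M+\frac{|U|}n\Bigr).
\end{equation}
By the assumption on $F_U$ and the triangle inequality for $\sqrt D$,
\[
 F_U(x)\le A_0F_*(x)+AN_x\sum_{j=-N_x}^{N_x-1}D(x+j,x+j+1).
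\]
The law of $U$ is invariant under rotations of $\mathbb Z_n$. So \eqref{eq:tour} and \eqref{eq:Fstar} give
\[
 \EE_u\sum_{x\in U}F_U(x)\le2u^{1/5}A_0B+\frac{12A\calJ}\gamma\,\EE_u\ind{\{0\in U\}}N_0^2 .
\]
At most $l$ arcs of cardinality $l$ contain $0$. For each such arc $I$,
\[
 \PP(0\in U,\ I\text{ is crowded})\le eu\,e^{-l/M}\bigl(1+(e-1)u\bigr)^l\le eu\,e^{-l/(2M)} .
\]
Therefore $\EE_u\ind{\{0\in U\}}N_0^2\le eu\sum_{l\ge1}l^3e^{-l/(2M)}\le CuM^4=Cu^{1/5}$, which ends the proof.
\end{proof}

\end{document}
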